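\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\KL}{\mathcal{K}\ell}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{On sums of hyper-Kloosterman sums over short intervals}
\author{Claude}
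\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linnik conjectured square-root cancellation in sums of Kloosterman sums over the modulus.
Over $\F_q[z]$, with $q$ fixed and of large characteristic, we prove such cancellation, up to a small power of the modulus, for hyper-Kloosterman sums of every rank as the modulus runs over any sufficiently short interval, or over the primes in it.
In longer intervals the only possible obstruction is the mean value over all moduli of the given degree, and for this we save a power.
For the classical Kloosterman sums the mean value vanishes, and we obtain Linnik's conjecture with a sharp cut-off, again up to a small power.
\end{abstract}

\maketitle

In 1962, Linnik \cite{Lin} conjectured that the signs of Kloosterman sums vary randomly with the modulus: once they are normalized to have size about one, their sum over the moduli $c\le x$ should be $O(x^{1/2+\epsilon})$.
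Kuznetsov \cite{Kuz} proved the bound $O(x^{2/3+\epsilon})$ by means of $GL(2)$ automorphic forms.
The exponent has not been improved, the difficulty being that the spectral method saves no power on intervals of length $x^{2/3}$ or less.

Much less is known for hyper-Kloosterman sums.
Bump, Friedberg and Goldfeld \cite{BFG} proposed to study their sums over the modulus using $GL(3)$, and Buttcane \cite{But} found the desired spectral expansion.
However, the trivial estimate of its spectral side is weaker, by the square root of the length of the sum, than the termwise application of Deligne's bound.
Arguments based on twisted multiplicativity, as in \cite{FM,KS}, save only powers of the logarithm.

In this paper, we study the problem over $\F_q[z]$.
Let $p$ be the characteristic, fix a nontrivial character $\psi$ of $\F_q$, and put $e(\sum_i x_iz^i)=\psi(x_{-1})$ on $\F_q((z^{-1}))$ and $|c|=q^{\deg c}$.
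For $k\ge2$, $a\ne0$ and $c$ monic, the normalized hyper-Kloosterman sum is
\[ \Kl_k(a;c)=|c|^{-\frac{k-1}{2}}\sum_{\substack{x_1,\ldots,x_k\ (\mathrm{mod}\ c)\\ x_1\cdots x_k\equiv1}} e\left(\frac{ax_1+x_2+\cdots+x_k}{c}\right). \]
Let $\cM_n$ be the set of monic polynomials of degree $n\ge1$.
An \emph{interval} in $\cM_n$ is a set
\[ I(c_0,h)=\{c : \deg(c-c_0)<h\}, \qquad c_0\in\cM_n,\quad 0\le h\le n. \]
We always write $X=q^n$ for the size of the moduli and $H=q^h$ for the length of the interval.
The symbol $\vartheta$ stands for any one of the constant function $1$, the M\"obius function $\mu$ and the von Mangoldt function $\Lambda$.

\begin{thm}
\label{thm:MainCor}
Let $k\ge2$ and $\epsilon>0$, and suppose $p$ is sufficiently large in terms of $k$ and $\epsilon$.
Then for every $a\ne0$, every $n$ and every interval $I\subset\cM_n$,
\[ \left|\sum_{c\in I}\vartheta(c)\Kl_k(a;c)\right|\le q\,|a|\,X^\epsilon\left(H^{1/2}+HX^{-\delta_k}\right), \qquad \delta_k=\frac{k-1}{4k-2}. \]
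\end{thm}

For the sums $\Kl_3$ of \cite{BFG,But}, this is square-root cancellation in every interval of length at most $X^{2/5}$.
For any $k$ and fixed $a$, it gives a power saving in every interval of length at least $X^{2\epsilon}$, provided $\epsilon<\delta_k$.
Both statements also hold for prime moduli.
To our knowledge, square-root cancellation over the modulus was not previously known in any global field for $k\ge3$, nor for prime moduli when $k=2$.

For the classical sums over all moduli, the second term can be removed.
Fix any total order on $\F_q$, and order the monic polynomials first by degree and then lexicographically from the leading coefficient, as one orders integers by their digits.

\begin{thm}
\label{thm:Linnik}
Let $\epsilon>0$, and suppose $p$ is sufficiently large in terms of $\epsilon$.
Then for every $a\neq0$, every interval $I$ and every monic $x$,
\[ \sum_{c\in I}\Kl_2(a;c)\ll_{a,q}H^{1/2}X^\epsilon, \qquad \sum_{c\le x}\Kl_2(a;c)\ll_{a,q}|x|^{1/2+\epsilon}. \]
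\end{thm}

Cogdell and Piatetski-Shapiro \cite{CPS} deduced Linnik's conjecture for function fields from Drinfeld's theorem, for sums cut off by the degree of $c$.
Such a sum corresponds to a smoothly weighted sum over $\Z$.
Theorem \ref{thm:Linnik} treats the sharp cut-off, which is responsible for Kuznetsov's exponent $2/3$.

These results fall short of the full conjecture in three ways.
They say nothing over $\Z$.
The characteristic must be large in terms of $\epsilon$.
Finally, for $k\ge3$ or for primes, the bound for the sum over all of $\cM_n$ is $X^{1-\delta_k+\epsilon}$ rather than $X^{1/2+\epsilon}$.

\section{Results}
Write $S(I)=\sum_{c\in I}\vartheta(c)\Kl_k(a;c)$.
The letter $C$ denotes a constant depending only on $k$, which may change from line to line.
The main theorem says that the long sum $S(\cM_n)$ is shared equally among the intervals, with a square-root error in each one.

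\begin{thm}
\label{thm:Main}
If $p\nmid 2k$, then for every $a\ne0$ and every interval $I\subset\cM_n$,
\[ \left|S(I)-\frac{H}{X}S(\cM_n)\right|\le C^n q\,|a|^{1/2}X^{1/p}H^{1/2}. \]
\end{thm}

The long sum requires a different argument.

\begin{thm}
\label{thm:Long}
If $p\nmid2k$, then for every $a\neq0$ we have $|S(\cM_n)|\le C^nq\,|a|\,X^{1-\delta_k+1/p}$.
\end{thm}

Since $C^n\le X^{\log C/\log p}$, Theorem \ref{thm:MainCor} follows from these two theorems.
Theorem \ref{thm:Linnik} is deduced in section \ref{sect:Classical}.

Theorem \ref{thm:Main} also applies to zeta functions of the kind considered in \cite{BFG}.
Let $\chi$ be a nontrivial continuous character of $1+z^{-1}\F_q[[z^{-1}]]$, and put $\chi(c)=\chi(c/z^{\deg c})$.
These characters play the role of $c^{it}$ with $t$ away from zero.
For large $n$, the function $\chi$ has mean zero on $\cM_n$ and is constant on each of $O_\chi(1)$ intervals partitioning $\cM_n$.
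The long sum therefore drops out, and we obtain

\begin{cor}
If $p\nmid2k$, the series $\sum_c\chi(c)\vartheta(c)\Kl_k(a;c)|c|^{-s}$, grouped by degree, converges for $\operatorname{Re}(s)>\frac12+\frac1p+\frac{\log C}{\log q}$.
\end{cor}

We now describe the proofs.
A simple root $\alpha$ of $c$ contributes to $\Kl_k(a;c)$ a finite field Kloosterman sum with parameter $a(\alpha)/c'(\alpha)^k$.
Because of the factor $c'(\alpha)$, we are not summing the traces of a fixed sheaf on the line, as in \cite{FLLX}, and the Riemann hypothesis for curves does not apply directly.
We work instead on the variety of ordered roots of $c$.
This model and its compactification come from Hast and Matei \cite{HM} and from Sawin \cite{Saw}, whose theorem on factorization functions in short intervals is the closest precedent for Theorem \ref{thm:Main} and has a similar loss from inseparable polynomials.
Following Sawin and Shusterman \cite{SS1}, we compare compactly supported and ordinary cohomology at infinity and then apply Artin's vanishing theorem.
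Our use of local triviality at infinity is also related to their notion of translation invariance \cite{SS2}, which they apply to sums with a fixed modulus.
For Gauss sums over varying moduli, where the sheaves are tame, see Ma \cite{Ma}.

The new difficulty is that our sheaf is wildly ramified wherever two roots collide.
We take a Fourier transform over the ring $\F_q[z]/(c)$ and observe that the result is invariant under changes of the coordinate $z$.
This lets us move clusters of roots independently without changing the transformed sheaf.
The points at infinity where these motions do not suffice are described by a differential congruence, and a specialization argument shows that they form a set of dimension at most $\deg a+2n/p$.

Theorem \ref{thm:Long} is proved by summing over the Kloosterman parameters one at a time.
Each time square-root cancellation fails, the Frobenius eigenvalues acquire a factor $q^k$.
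They are algebraic integers of bounded size, so this cannot happen too often.

\section{Further Explorations}
The following problems remain.
\begin{itemize}
\item In large characteristic, Theorem \ref{thm:Main} reduces square-root cancellation in all intervals to the single estimate $S(\cM_n)\ll X^{1/2+\epsilon}$.
This is the analogue of excluding exceptional eigenvalues.
The proof of Theorem \ref{thm:Long} uses very little about the variety of roots, so there may be room to improve $\delta_k$.

\item We have treated $a$ as essentially fixed.
Selberg's form of the conjecture would replace the power of $|a|$ by $|a|^\epsilon$.
Our loss arises because the coordinate changes must fix the zeros of $a$.

\item The proof of Theorem \ref{thm:Main} uses only a few properties of the Kloosterman sums, collected in section \ref{sect:Prelim}.
It should extend to other complete exponential sums, and perhaps to moduli in arithmetic progressions.
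\end{itemize}

\section{Background}
From now on $p\nmid2k$ and $A=\deg a$, and $\kk$ is an algebraic closure of $\F_q$.
Sheaves are constructible $\overline{\mathbb{Q}}_\ell$-sheaves, we identify $\overline{\mathbb{Q}}_\ell$ with $\mathbb{C}$, and cohomology is taken over $\kk$.
We write $\cL(f)$ for the Artin--Schreier sheaf attached to $\psi$ and a function $f$.

\subsection{Weights and divisibility}
We use two theorems of Deligne.
If a sheaf $\cE$ is mixed of weights $\le w$, then $R^if_!\cE$ is mixed of weights $\le w+i$ \cite[3.3.1]{WeilII}.
Call $\cE$ \emph{$m$-divisible} if, at every point over a finite field $\F_Q$, its Frobenius eigenvalues are $Q^m$ times algebraic integers.
If $\cE$ is $m$-divisible, then so is $R^if_!\cE$ \cite[5.2.2]{SGA7}.

The compactly supported direct image of $\cL(x_1+\cdots+x_k)$ under the product map $\Gm^k\to\Gm$ is concentrated in degree $k-1$, where it is the Kloosterman sheaf $\KL$.
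This sheaf is lisse of rank $k$, pure of weight $k-1$, $0$-divisible and geometrically irreducible.
It is tame at $0$, and all its slopes at $\infty$ equal $1/k$ \cite[Ch. 4]{Katz88}.

\subsection{Vanishing of cohomology}
\begin{lem}
\label{lem:Artin}
Let $j:V\to\overline V$ be the complement of a hyperplane section in a projective variety, and let $\cE$ be a sheaf on $V$.
Suppose the restriction of $Rj_*\cE$ to $\overline V\setminus V$ is supported on a closed set of dimension at most $\Delta$, where $\Delta\ge0$.
Then $H^i_c(V,\cE)=0$ for $i>\dim V+\Delta+1$.
\end{lem}
\begin{proof}
By Artin's theorem \cite[4.1.1]{BBD}, we have $H^i(V,\cE)=0$ for $i>\dim V$, and the support of $R^mj_*\cE$ has dimension at most $\dim V-m$.
The cohomology of $R^mj_*\cE$ on the boundary therefore vanishes in degrees above $2\min(\Delta,\dim V-m)\le\Delta+\dim V-m$.
Now use the exact sequence $H^{i-1}(\overline V\setminus V,Rj_*\cE)\to H^i_c(V,\cE)\to H^i(V,\cE)$.
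\end{proof}

\begin{lem}
\label{lem:Clean}
Let $s,u$ be functions on a variety $Y$, let $\cD$ be any complex on $Y$, and let $d\ge1$.
On $Y\times\A^1$, with coordinate $\phi$ on the second factor, extend $\cL(\phi/(us^d))$ by zero from $\{su\ne0\}$.
If $j$ is the inclusion of $\{s\ne0\}$, then $Rj_*j^*\big(\pr_Y^*\cD\otimes\cL(\phi/(us^d))\big)$ has zero stalks along $s=0$.
\end{lem}
\begin{proof}
The extension by zero of $\cL(\phi y)$ to $\PP^1\times\A^1$ is universally strongly locally acyclic over $\PP^1$ \cite[1.3.1.2]{Lau}.
Pull back by $y=1/(us^d)$.
By \cite[2.10]{Ill}, the complex in question is then $\pr_Y^*(Rj_*j^*\cD)\otimes\cL(\phi/(us^d))$, and the second factor vanishes along $s=0$.
\end{proof}

\section{Preliminaries on Kloosterman complexes}
\label{sect:Prelim}
\subsection{Finite algebras}
Let $B$ be a finite locally free algebra of rank $n$ over a base variety, and let $b,t\in B$.
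Call a linear form $\xi$ on $B$ \emph{nondegenerate} if the pairing $\xi(xy)$ is perfect.
Let $x$ range over the variety $\{x\in B^k : x_1\cdots x_k=1\}$, and write $\pi$ for the projection to the base.
For a nondegenerate $\xi$, define
\[ \cF(B,b,\xi)=R\pi_!\,\cL\big(\xi(bx_1+x_2+\cdots+x_k)\big). \]
Letting $\xi$ also range over all nondegenerate forms, define
\[ \cG(B,b,t)=R\pi_!\,\cL\big(\xi(bx_1+x_2+\cdots+x_k-t)\big). \]
These complexes commute with base change and depend only on the isomorphism class of the data.
By the K\"unneth formula, a product decomposition of $B$ gives a tensor product decomposition of each.
For any unit $\nu\in B$, replacing $(\xi,x_1,x_2,\ldots,x_k)$ by $(\xi(\nu^{-1}\,\cdot),\nu^{1-k}x_1,\nu x_2,\ldots,\nu x_k)$ shows that
\begin{equation}
\label{eq:Scale}
\cG(B,\nu^kb,\nu t)\cong\cG(B,b,t).
\end{equation}
If $t$ ranges over $B$ and $\xi$ is nondegenerate, Fourier inversion gives
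\begin{equation}
\label{eq:Inversion}
R\pi_!\big(\cG(B,b,t)\otimes\cL(\xi(t))\big)\cong\cF(B,b,\xi)[-2n](-n).
\end{equation}

\begin{lem}
\label{lem:Local}
Let $B=\F_Q[y]/(y^e)$, let $\xi$ be nondegenerate, and let a bar denote reduction modulo $y$.
\begin{enumerate}
\item $\cF(B,b,\xi)$ is concentrated in degree $e(k-1)$ and has dimension at most $k$.
\item If $e=1$, it is the stalk of $\KL$ at $b\,\xi(1)^k$ when $b\ne0$, and is one-dimensional with trivial Frobenius action when $b=0$.
\item If $e\ge2$, it vanishes when $\bar b=0$, and otherwise its Frobenius eigenvalues are $Q^{e(k-1)/2}$ times roots of unity.
\item If $e\ge2$, then $\cG(B,b,t)=0$ unless $\bar t^{\,k}=k^k\bar b$.
\end{enumerate}
\end{lem}
\begin{proof}
The case $e=1$ follows from the definition of $\KL$ and, for $b=0$, from the cohomology of $\cL(x)$ on $\Gm$.

Let $e\ge2$, and put $(u_1,\ldots,u_k)=(bx_1,x_2,\ldots,x_k)$.
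The vector group $\{\sum\epsilon_i=0\}$ acts freely by $x_i\mapsto x_i(1+\epsilon_iy^{e-1})$.
This changes the phase by $\xi(y^{e-1})\sum\epsilon_i\bar u_i$, and $\xi(y^{e-1})\ne0$.
Hence only the locus $\bar u_1=\cdots=\bar u_k$ contributes to $\cF$ or $\cG$.
It is empty if $\bar b=0$.
In $\cG$ we may also add to $\xi$ any multiple of the form $x\mapsto\bar x$, which restricts us further to $\sum\bar u_i=\bar t$.
Since $\prod\bar u_i=\bar b$, this proves (4).

Now let $\bar b\ne0$; we may enlarge $\F_Q$.
The contributing locus has one component for each of the $k$ solutions $\rho\in B$ of $\rho^k=b$, given by $u_i=\rho v_i$ with $\bar v_i=1$ and $\prod v_i=1$.
As $p\nmid2k$, the function $\sum v_i$ on $\{\prod v_i=1\}$ has a nondegenerate critical point at $(1,\ldots,1)$.
By the formal Morse lemma, the component is isomorphic to $(yB)^{k-1}$, with phase $k\xi(\rho)+\sum_{i<k}\xi(\rho\eta_i^2)$.
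The quadratic form $\xi(\rho\eta^2)$ on $yB$ has rank $e-2$ and a one-dimensional radical.
Its cohomology is therefore one-dimensional, in degree $e$, with eigenvalue $Q$ times a product of $e-2$ quadratic Gauss sums, up to sign.
\end{proof}

\begin{lem}
\label{lem:Tame}
Let $\cH$ be the complex $b\mapsto\cG(\kk,b,1)$ on $\A^1$.
Its cohomology sheaves are tamely ramified at $b=0$.
\end{lem}
\begin{proof}
By \eqref{eq:Scale}, the pullback of $\cH$ by the tame cover $b=t^{-k}$ is $t\mapsto\cG(\kk,1,t)$.
Up to a shift, this is the Fourier transform of the pullback of $\KL$ by the $k$-th power map, extended by zero.
That sheaf is lisse on $\Gm$, tame at $0$, and has slopes $1$ at $\infty$.
By Laumon's stationary phase theorem \cite[2.3.3.1, 2.4.3]{Lau}, the monodromy of the Fourier transform at $\infty$ comes entirely from the point $0$, and is tame.
\end{proof}

\subsection{From weights to sums}
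For $\alpha\in\A^n$, put
\[ c_\alpha=\prod_{i=1}^n(z-\alpha_i)=z^n+\gamma_1z^{n-1}+\cdots+\gamma_n, \qquad B_\alpha=\kk[z]/(c_\alpha). \]
We regard $\gamma_j$ as a function of either $\alpha$ or the polynomial, and set $\gamma_j=0$ for $j>n$.
Let $\lambda(x)$ be the coefficient of $z^{n-1}$ in the remainder of $x$ modulo $c_\alpha$.
This is a nondegenerate form on $B_\alpha$, and it equals the coefficient of $z^{-1}$ in $x/c_\alpha$.

By Lemma \ref{lem:Local}, the complex $\cF(B_\alpha,a,\lambda)$ on $\A^n$ consists of a single sheaf $\cK$ in degree $n(k-1)$.
It is mixed of weights $\le n(k-1)$.
It is pulled back from the space of monic polynomials, where its trace function is $\pm X^{(k-1)/2}\Kl_k(a;c)$.
In particular $|\Kl_k(a;c)|\le k^n$, so Theorems \ref{thm:Main} and \ref{thm:Long} are trivial when $A\ge n$.
\emph{In their proofs we assume $A<n$.}

Fix $c_0\in\cM_n$ and $1\le d\le n$, and define
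\[ V=\{\alpha\in\A^n : \gamma_j(\alpha)=\gamma_j(c_0)\text{ for }1\le j<d\}. \]
This is finite over an affine space of dimension $n-d+1$.

\begin{prop}
\label{prop:Sums}
Let $\beta\in\F_q$.
If the weights of $H^*_c(V,\cK\otimes\cL(\beta\gamma_d))$ are at most $n(k-1)+w$, then
\[ \left|\sum_{c\in I(c_0,n-d+1)}\vartheta(c)\Kl_k(a;c)\psi(\beta\gamma_d(c))\right|\le C^nq^{w/2}. \]
\end{prop}
\begin{proof}
Let $S_m$ be the same sum formed over $\F_{q^m}$ with the character $\psi\circ\Tr$.
For a permutation $\sigma$, let $N_\sigma(c)$ count the $\alpha$ with $c_\alpha=c$ and $\alpha_i^{q^m}=\alpha_{\sigma(i)}$ for all $i$.
The average of $N_\sigma(c)$ over $\sigma$ is $1$, the average of $\sgn(\sigma)N_\sigma(c)$ is $(-1)^n\mu(c)$, and $N_\sigma(c)=\Lambda(c)$ for an $n$-cycle $\sigma$.
The trace formula for Frobenius composed with $\sigma$ thus gives $S_m=O(q^{mw/2})$, with a constant independent of $m$.

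We claim that $S_m=\sum_i n_i\omega_i^m$ with distinct $\omega_i$ and nonzero integers $n_i$ satisfying $\sum|n_i|\le C^n$.
The growth bound then forces $|\omega_i|\le q^{w/2}$, and the proposition follows on taking $m=1$.

By \cite{Bom} or \cite[Thm 12]{Katz01}, the complete exponential sums of a polynomial of degree $D$ in $N$ variables have such an expression with $\sum|n_i|\le O_D(1)^N$.
For $\vartheta=1$, take as variables the free coefficients of $c$, of polynomials $x_0,\ldots,x_k$ of degree $<n$, and of the uniquely determined quotients $y_0,y_1$ in
\[ x_1\cdots x_k=1+cy_0,\qquad ax_1+x_2+\cdots+x_k=x_0+cy_1. \]
The phase is linear in these variables.
Detecting the equations by additive characters gives a polynomial of degree $k+1$ in $O_k(n)$ variables, and normalization only rescales the $\omega_i$.

For $\vartheta=\mu$, the polynomial $c$ is squarefree exactly when $c'y_2=1+cy_3$ has a solution with $\deg y_2<n$, which is then unique.
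For such $c$, the Hasse--Davenport relation gives
\[ \sum_{y\ (\mathrm{mod}\ c)}e(c'y^2/c)=\mu(c)(-g)^{mn}, \qquad g=\sum_{y\in\F_q}\psi(y^2). \]
So $\mu$ costs $O(n)$ further variables and equations of bounded degree.
For $\vartheta=\Lambda$, use $\Lambda(c)=\sum_{c=c_1c_2}\mu(c_1)\deg c_2$ and treat each value of $\deg c_1$ in the same way.
\end{proof}

\section{Sums over short intervals}
Let $\beta\ne0$.
Let $\overline V\subset\PP^n$ be the set of $[\alpha:s]$ with $\gamma_j(\alpha)=\gamma_j(c_0)s^j$ for $1\le j<d$, and let $j:V\to\overline V$ be the inclusion of $\{s\ne0\}$.
Define $\Omega\subset\A^n$ to be the set of $\alpha$ with $\gamma_1=\cdots=\gamma_{d-1}=0$ for which some nonzero $R\in\kk[z]$ satisfies
\begin{equation}
\label{eq:Bad}
\deg R<n+d,\qquad R(\alpha_1)=\cdots=R(\alpha_n)=0,\qquad c_\alpha\mid z^A(kzR'-AR).
\end{equation}
These conditions are linear in $R$, so $\Omega$ is a closed cone.
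In section \ref{sect:Boundary}, we will show

\begin{prop}
\label{prop:Boundary}
The stalk of $Rj_*(\cK\otimes\cL(\beta\gamma_d))$ vanishes at every boundary point $[\alpha:0]$ with $\alpha\notin\Omega$.
\end{prop}

\begin{prop}
\label{prop:Dim}
We have $\dim\Omega\le A+2n/p+1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $h<n$ and take $d=n-h$, so $\dim V=h+1$.
By the two propositions, Lemma \ref{lem:Artin} applies with $\Delta=A+2n/p$.
Hence $H^i_c(V,\cK\otimes\cL(\beta\gamma_d))$ vanishes for $i>h+A+2n/p+2$, and Proposition \ref{prop:Sums} applies with $w=h+A+2n/p+2$.
Write $I_h=I(c_0,h)$.
By orthogonality,
\[ S(I_h)-\frac1qS(I_{h+1})=\frac1q\sum_{\beta\ne0}\psi(-\beta\gamma_d(c_0))\sum_{c\in I_{h+1}}\vartheta(c)\Kl_k(a;c)\psi(\beta\gamma_d(c)), \]
which is at most $C^nq|a|^{1/2}X^{1/p}q^{h/2}$ in absolute value.
Replace $h$ by $h+i$, multiply by $q^{-i}$, and sum over $0\le i<n-h$.
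The left side telescopes to $S(I_h)-q^{h-n}S(\cM_n)$, and $\sum_i q^{-i/2}$ is bounded.
\end{proof}

\section{Analyzing the boundary}
\label{sect:Boundary}
\subsection{Fourier inversion at infinity}
We begin the proof of Proposition \ref{prop:Boundary}.
By smooth base change, we may work on the punctured affine cone $\widetilde V$ over $\overline V$.
For $s\ne0$, the substitution $z\mapsto z/s$ identifies the data $(B_{\alpha/s},a,\lambda)$ with $(B_\alpha,s^{-A}a_s,s^{n-1}\lambda)$, where
\[ a_s(z)=s^Aa(z/s). \]
This is a polynomial in $s$ and $z$, and $a_0$ is a nonzero multiple of $z^A$.

Apply \eqref{eq:Inversion}, and compactify the $t$-space by writing $t=T/(us^{n+d-1})$, where $T$ is a polynomial of degree $<n$ and $[T:u]\in\PP^n$.
Let $U$ be the affine space of all $(\alpha,s,T,u)$.
On $U$, define the functions
\[ \phi_j=\gamma_j(\alpha)-\gamma_j(c_0)s^j\quad(1\le j<d),\qquad \phi_d=\lambda(T)+\beta u\gamma_d(\alpha), \]
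and the complexes
\[ \cG^\flat=\cG\left(B_\alpha,s^{-A}a_s,\frac{T}{us^{n+d-1}}\right),\qquad \cC=\cG^\flat\otimes\cL\left(\frac{\phi_d}{us^d}\right), \]
extended by zero from $\{su\ne0\}$.
Let $W=\{\phi_1=\cdots=\phi_{d-1}=0\}\subset U$.

Up to shift and twist, $\cK\otimes\cL(\beta\gamma_d)$ is the direct image of $\cC$ along the proper map $\widetilde V\times\PP^n\to\widetilde V$, over $s\ne0$.
Fix a point $P=(\alpha,0,T,u)\in W$ with $\alpha\notin\Omega$ and $(T,u)\ne0$.
By proper and smooth base change, it suffices to show that $Rj_*j^*(\cC|_W)$ vanishes at $P$, where $j$ again denotes the inclusion of $\{s\ne0\}$.
We do this by reducing to Lemma \ref{lem:Clean}, in two cases.

\subsection{The case where $T$ is nonzero at some root}
Suppose $T(\alpha_{i_0})\ne0$ at $P$, and let $\Sigma$ be the set of $i$ with $\alpha_i=\alpha_{i_0}$ at $P$.
Near $P$, the polynomials $c_1=\prod_{i\in\Sigma}(z-\alpha_i)$ and $c_2=c_\alpha/c_1$ are coprime.
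We may therefore use the remainders $T_1,T_2$ of $T$ modulo $c_1,c_2$ as coordinates in place of $T$.
Correspondingly $\cG^\flat=\cG_1\otimes\cG_2$, where $\cG_2$ does not involve $T_1$.

For $i\in\Sigma$, the function
\[ b_i=u^ks^{k(n+d-1)-A}\,a_s(\alpha_i)\,T(\alpha_i)^{-k} \]
is regular near $P$ and vanishes at $P$, since $A<n$.
In particular $b_i\ne k^{-k}$ near $P$.
By Lemma \ref{lem:Local}(4), the complex $\cG_1$ therefore vanishes near $P$ wherever two of the $\alpha_i$, $i\in\Sigma$, coincide.
By \eqref{eq:Scale}, it is the extension by zero of $\bigotimes_{i\in\Sigma}b_i^*\cH$ from the open set where these roots are distinct and $su\ne0$.

By Lemma \ref{lem:Tame}, on the strict henselization of $\A^1$ at $0$, the complex $\cH$ is a successive extension of shifts of the skyscraper sheaf and of Kummer sheaves extended by zero.
On the strict henselization at $P$, the pullback of any such sheaf by $b_i$ is unchanged when $b_i$ is multiplied by the unit $T(\alpha_i)^k$.
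So there $\cG^\flat$ is a successive extension of complexes that do not involve $T_1$.

Since $\lambda$ is nondegenerate, $\phi_d$ is an affine function of $T_1$ with nonzero linear part.
Near $P$, it can thus replace one coefficient of $T_1$ as a coordinate.
The equations of $W$ do not involve $T$, so Lemma \ref{lem:Clean} applies to each piece of the extension.

\subsection{The case where $T$ vanishes at every root}
We now move the roots.
For $v$ in the space of polynomials of degree $<n$, put
\[ \varphi(z)=z+a_s(z)v(z),\qquad \alpha^v=(\varphi(\alpha_1),\ldots,\varphi(\alpha_n)). \]
Since $c_\alpha$ divides $c_{\alpha^v}\circ\varphi$, substitution of $\varphi$ defines a homomorphism $\iota:B_{\alpha^v}\to B_\alpha$, which is an isomorphism for $v$ near $0$.
We have $a_s\circ\varphi=\kappa a_s$ for a polynomial $\kappa=1+a_s'v+O(v^2)$.
As $p\nmid k$, on an \'etale neighborhood of $(0,P)$ there is a unit $\nu\in B_\alpha$ with $\nu^k=\kappa$ and $\nu=1$ along $v=0$.
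On this neighborhood, define a map to $U$ by
\[ \Theta(v;\alpha,s,T,u)=(\alpha^v,s,\iota^{-1}(\nu T),u). \]
It is the identity along $v=0$, and it preserves $s$ and $u$.
By \eqref{eq:Scale}, it satisfies $\Theta^*\cG^\flat\cong\pr_U^*\cG^\flat$.

We differentiate in $v$ at $(0,P)$.
Write $c=c_\alpha$ and $DT=a_0T'-a_0'T/k$.
The first-order variations of $c$ and $T$ have degree $<n$ and satisfy
\[ \delta c\equiv-va_0c',\qquad \delta T\equiv-v\,DT \pmod c. \]
Let $g_j=z^{j-1}+\gamma_1z^{j-2}+\cdots+\gamma_{j-1}$.
For $\deg f<n$, the coefficient of $z^{n-j}$ in $f$ is $\lambda(g_jf)$.
Hence
\[ \delta\phi_j=-\lambda(va_0g_jc')\quad(j<d),\qquad \delta\phi_d=-\lambda\big(v(DT+\beta ua_0g_dc')\big). \]

We claim that these $d$ linear forms in $v$ are independent.
Since $\lambda$ is nondegenerate, a nontrivial relation $\sum\epsilon_j\delta\phi_j=0$ would give
\[ \epsilon_dDT+a_0gc'\equiv0\pmod c,\qquad g=\sum_{j<d}\epsilon_jg_j+\epsilon_d\beta ug_d. \]
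Then $R=\epsilon_dT+gc$ has degree $<n+d$, vanishes at every $\alpha_i$, and satisfies $c\mid DR$.
So it satisfies \eqref{eq:Bad}.
It is also nonzero.
Indeed, $R=0$ forces $\epsilon_dT=0$ and $g=0$, hence $\epsilon_j=0$ for $j<d$ and $\epsilon_du=0$, which is impossible as $(T,u)\ne0$.
This contradicts $\alpha\notin\Omega$ and proves the claim.

Choose a $d$-dimensional space $E$ of polynomials $v$ on which the $\delta\phi_j$ are independent.
Let $Y$ be the fiber of $\phi=(\phi_1,\ldots,\phi_d):U\to\A^d$ through $P$.
By the claim, $Y$ is smooth at $P$, and the two maps
\[ \Theta:E\times Y\to U,\qquad (\phi\circ\Theta,\pr_Y):E\times Y\to\A^d\times Y, \]
defined on an \'etale neighborhood of $(0,P)$, are \'etale there.
Thus $U$ is \'etale-locally $\A^d\times Y$ near $P$, in such a way that $\phi$ is the first projection and $s$, $u$ and $\cG^\flat$ are pulled back from $Y$.
Setting $\phi_1=\cdots=\phi_{d-1}=0$ puts us in the situation of Lemma \ref{lem:Clean}.
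This completes the proof of Proposition \ref{prop:Boundary}.

\subsection{The dimension of the exceptional set}
We now prove Proposition \ref{prop:Dim}.
Let
\[ \Omega'=\Omega\cap\{\gamma_j=0\text{ for }d\le j<d+A\},\qquad J_0=\{0\le j<n : kj\equiv A\ (\mathrm{mod}\ p)\}. \]
As $\Omega$ is a cone, $\dim\Omega\le\dim\Omega'+A$.
Write $R=\sum\tau_jz^j$.
Call a pair $(Y,J)$ \emph{admissible} if $Y\subset\Omega'$ is an irreducible closed cone, $J\subset J_0$, and at the generic point of $Y$ the system \eqref{eq:Bad} has a nonzero solution with $\tau_j=0$ for all $j\in J$.
Let $m(Y)$ be the number of coordinates $\alpha_i$ vanishing identically on $Y$.

We will show that an admissible pair with $\dim Y\ge1$ gives rise to another, $(Y',J')$, with $Y'\subset Y$, $J'\supset J$ and $\dim Y'=\dim Y-1$, such that either $J'\ne J$ or $m(Y')\ge m(Y)+p$.
This step can be taken at most $\lceil n/p\rceil+\lfloor n/p\rfloor$ times.
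Starting from any component of $\Omega'$ and $J=\emptyset$, we get $\dim\Omega'\le2n/p+1$, as required.

The system \eqref{eq:Bad} is homogeneous if $\alpha_i$ has degree $1$ and $\tau_j$ has degree $-j$.
We may therefore choose the solution $R$ so that each $\tau_j\in\kk[Y]$ is homogeneous of degree $D_0-j$, for some $D_0$.
Let $M=\deg R$.
There are three cases.

First, suppose that at the generic point $c_\alpha$ has a nonzero root $\alpha_i$ of multiplicity at least $p$.
Take $J'=J$, and let $Y'$ be a component of $Y\cap\{\alpha_i=0\}$.
This pair is admissible because the existence of a nonzero solution is a closed condition, and $m(Y')\ge m(Y)+p$.

Second, suppose $\tau_j\ne0$ for some $j\in J_0$ with $j<M$.
The function $\tau_M/\tau_j$ is homogeneous of negative degree, so it is not regular on the normalization of $Y$.
Hence it has a pole along a prime divisor, which is stable under scaling.
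Divide $R$ by a coefficient of least order along this divisor, and then restrict to the divisor.
This gives a nonzero solution in which the coefficient of $z^j$ vanishes.
Take $J'=J\cup\{j\}$, and let $Y'$ be the image of the divisor.

Finally, suppose neither case occurs; we derive a contradiction.
At the generic point, let $c_\alpha$ have distinct nonzero roots $\zeta_1,\ldots,\zeta_N$, with multiplicities $e_1,\ldots,e_N<p$.
Here $N\ge1$, since $\dim Y\ge1$.
If $R$ had order $f$ at $\zeta_i$ with $1\le f\le e_i$, then $kzR'-AR$ would have order exactly $f-1$ there, contrary to \eqref{eq:Bad}.
So $R$ has order at least $e_i+1$ at $\zeta_i$.

Let $f_0<M$ be the order of $R$ at $0$, and put $m=m(Y)$.
If $f_0<m-A$, then \eqref{eq:Bad} gives $kf_0\equiv A\pmod p$, and we would be in the second case.
So $f_0\ge m-A$, and
\[ n+d>M\ge(m-A)+(n-m+N). \]
Thus $N<d+A$.
On the other hand, $\gamma_j=0$ for $1\le j<d+A$, so Newton's identities give $\sum_ie_i\zeta_i^j=0$ for $1\le j\le N$.
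The Vandermonde determinant is nonzero, so $p$ divides every $e_i$.
This is a contradiction.

\section{Bounds on the long sum}
In this section, we prove Theorem \ref{thm:Long}.

\subsection{Products of Kloosterman sheaves}
\begin{lem}
\label{lem:Divisible}
If $\cE$ is an $m$-divisible sheaf on $\Gm$ over $\F_Q$, with $m\ge0$, then $H^2_c(\Gm,\cE\otimes\KL)$ is $(m+k)$-divisible.
\end{lem}
\begin{proof}
Let $\omega$ be a Frobenius eigenvalue.
It is an algebraic integer, so it suffices to show $v(\omega)\ge m+k$ for each $p$-adic valuation $v$ with $v(Q)=1$.
On a dense open set where $\cE$ is lisse, the description of $H^2_c$ by coinvariants gives a nonzero map $\cE\to\KL^\vee\otimes(\omega/Q)^{\deg}$.
It is surjective because $\KL$ is irreducible.
So at a point of degree $f$ of this open set, every eigenvalue $\eta$ of $\KL$ satisfies
\[ f(v(\omega)-1)-v(\eta)\ge fm. \]
By purity, $\sum_\eta Q^{f(k-1)}/\eta$ is the complex conjugate of the trace of $\KL$.
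Up to sign, it is a sum of $(Q^f-1)^{k-1}$ roots of unity of order dividing $p$, so it is a $v$-adic unit.
Hence some $\eta$ has $v(\eta)\ge f(k-1)$, and the lemma follows.
(All of these valuations were determined by Sperber \cite{Spe}.)
\end{proof}

\begin{prop}
\label{prop:Products}
Let $Y$ be a variety of dimension at most $N$ over a finite field, and let $f=(f_1,\ldots,f_N):Y\to\Gm^N$ have fibers of dimension at most $\Delta$.
Let $\cE$ be a $0$-divisible sheaf on $Y$, mixed of weights $\le0$.
Then the weights of $H^*_c(Y,\cE\otimes\bigotimes_if_i^*\KL)$ are at most $\frac{2k}{2k-1}(kN+\Delta)$.
\end{prop}
\begin{proof}
Let $\pi_i$ forget the coordinate $x_i$.
By the Leray spectral sequence, any eigenvalue $\omega$ occurs in some $\cE_N$, where
\[ \cE_0=R^jf_!\cE,\qquad \cE_i=R^{j_i}\pi_{i!}(\cE_{i-1}\otimes x_i^*\KL),\qquad j\le2\Delta,\quad j_i\in\{0,1,2\}. \]
The support of $\cE_0$ has dimension at most $N-j/2$.
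The dimension of the support never increases, and it drops at each step with $j_i\ge1$.
So if $r$ is the number of $i$ with $j_i=2$, then $\sum j_i\le N-j/2+r$.
The weight $w$ of $\omega$ therefore satisfies
\[ w\le N(k-1)+j+\textstyle\sum j_i\le kN+\Delta+r. \]
Applying Lemma \ref{lem:Divisible} to the fibers of each $\pi_i$ shows that $\cE_N$ is $kr$-divisible.
A Weil number that is an algebraic integer has nonnegative weight, so $w\ge2kr$.
Eliminating $r$ gives the result.
\end{proof}

\subsection{The variety of roots}
Over a finite extension of $\F_q$, stratify $\A^n$ according to which of the $\alpha_i$ are equal to each other and to each zero of $a$.
By Lemma \ref{lem:Local}, we may discard the strata where a zero of $a$ is a multiple root of $c=c_\alpha$.
On a remaining stratum, let $\alpha_1,\ldots,\alpha_N$ be the simple roots that are not zeros of $a$, and let $N'$ be the number of distinct multiple roots.
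Then $N+2N'\le n$.

Project the stratum to $\A^{N'}$ by recording the multiple roots, and let $Y$ be the fiber over a closed point.
It is open in $\A^N$.
By Lemma \ref{lem:Local},
\[ \cK|_Y\cong\cE\otimes\bigotimes_{i=1}^Nf_i^*\KL,\qquad f_i=\frac{a(\alpha_i)}{c'(\alpha_i)^k}. \]
Here $\cE$ is a constant twist, of weight at most $(n-N)(k-1)$, of a sheaf whose Frobenius eigenvalues are roots of unity.

To bound the fibers of $f$, we bound the dimension of the space of relations $\sum_iy_i\,d\log f_i=0$ at a point of $Y$.
Put $R=c\sum_{i\le N}y_i/(z-\alpha_i)$, a polynomial of degree $<n$ which determines the $y_i$.
Direct differentiation shows that the coefficient of $d\alpha_j$ in $\sum_iy_i\,d\log f_i$ is
\[ \frac{(a'R-kaR')(\alpha_j)}{a(\alpha_j)c'(\alpha_j)}. \]
So for a relation, $a'R-kaR'$ vanishes at $\alpha_1,\ldots,\alpha_N$.
It also vanishes at the other simple roots of $c$, where $a=R=0$, and to order at least $e-1$ at a root of multiplicity $e\ge2$.
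It is thus divisible by a fixed polynomial of degree $n-N'$.
As its degree is less than $n+A$, it lies in a space of dimension $A+N'$.
Moreover, if $a'R-kaR'=0$ and $R\ne0$, then $k\deg R\equiv A\pmod p$, so such $R$ span a space of dimension at most $n/p+1$.
Hence the fibers of $f$ have dimension at most $\Delta=A+N'+n/p+1$.

Apply Proposition \ref{prop:Products} to each $Y$, and add $2N'$ for the cohomology of the base.
The weights on the stratum are at most
\begin{align*}
&(n-N)(k-1)+\frac{2k}{2k-1}(kN+\Delta)+2N' \\
&\qquad=n(k-1)+\frac{3k-1}{2k-1}(N+2N')+\frac{2k}{2k-1}\left(A+\frac np+1\right).
\end{align*}
Since $\frac{3k-1}{2k-1}=2(1-\delta_k)$, the weights of $H^*_c(\A^n,\cK)$ are at most
\[ n(k-1)+2(1-\delta_k)n+2(A+n/p+1). \]
Theorem \ref{thm:Long} now follows from Proposition \ref{prop:Sums} with $d=1$ and $\beta=0$.

\section{An aside on the classical Kloosterman sums}
\label{sect:Classical}
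For $k=2$ and $\vartheta=1$, the long sum can be evaluated without automorphic forms.
Suppose $n\ge A+3$.
Let $c\in\cM_n$, let $x$ be prime to $c$ with $\deg x<n$, and let bars denote modular inverses.
Then $e(x/c)=\psi(x_{n-1})$, where $x_{n-1}$ is the coefficient of $z^{n-1}$ in $x$.
Since $e(a/(cx))=1$, reciprocity gives $e(a\bar x/c)=e(-a\bar c/x)$.
Summing over $c$ first produces a Ramanujan sum:
\[ X^{1/2}S(\cM_n)=X\sum_{\substack{x\ne0\\ \deg x<n}}\frac{\psi(x_{n-1})}{|x|}\sum_{\substack{b\mid(a,x)\\ b\text{ monic}}}|b|\,\mu(x/b). \]
The mean of $\mu$ over the monic polynomials of degree $j$ is $1$ for $j=0$, is $-1$ for $j=1$, and is $0$ for $j\ge2$.
For each $b$, only $\deg x=\deg b$ and $\deg x=\deg b+1$ contribute.
In both cases $x_{n-1}=0$, and the two contributions cancel.
Thus $S(\cM_n)=0$ for $n\ge A+3$.

Theorem \ref{thm:Main} now gives the first bound of Theorem \ref{thm:Linnik}.
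For the second, let $n=\deg x$.
The moduli of degree less than $n$ contribute $O_{a,q}(1)$, and the set $\{c\in\cM_n : c\le x\}$ is a disjoint union of at most $qn$ intervals.
We apply Theorem \ref{thm:Main} to each of these and absorb the factor $n$ into $C^n$.

\end{document}
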